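# Heat equation on Martinet, Engel and Cartan structures: observability and abnormal curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the heat equation of the sub-Laplacian on an analytic torus bundle over a compact surface, with controls supported in a tube, that is, a union of fibres. In step at most three, we prove that it is null controllable in some time if and only if the closure of the tube meets every maximal abnormal curve. The minimal time is then positive unless the tube is dense. This covers Heisenberg, Martinet, Engel and Cartan structures. For circle bundles the criterion holds in every step, provided the tube contains finitely many singular fibres, and this proviso cannot be dropped. The proof deforms the surface into the complex domain while keeping the curvature real.

## 1. Introduction

We consider the control problem

$$
\begin{cases}\partial_t f-\Delta_H f=\mathbf 1_{\pi^{-1}(\omega)}\,h&\text{in }(0,T)\times M,\\ f=0&\text{on }(0,T)\times\partial M,\\ f(0)=f^0\in L^2(M),\end{cases}\tag{1}
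$$

in the following setting.

- $\Sigma$ is a compact connected oriented surface, possibly with smooth boundary, and $\omega\subset\Sigma$ is a nonempty open set. The surface has a real-analytic metric with area form $d\sigma$.
- $\pi:M\to\Sigma$ is a principal $\mathbb T^m$-bundle, $\mathbb T=\mathbb R/2\pi\mathbb Z$. It has a connection with curvature $B\,d\sigma$, where $B:\Sigma\to\mathbb R^m$ is real-analytic.
- In local coordinates $(x_1,x_2,z)$, the horizontal lift of $\partial_j$ is $\partial_j-A_j\cdot\partial_z$, with $dA=B\,d\sigma$. The operator $-\Delta_H$ is associated with the form $\int_M|\nabla_Hf|^2\,d\sigma\,dz$.

Beauchard and Cannarsa [2] treated the Heisenberg case: $\Sigma=[-1,1]\times\mathbb T$, $m=1$ and $B$ a nonzero constant.

For $\theta\in\mathbb S^{m-1}$ put

$$b_\theta=\theta\cdot B,\qquad Z_\theta=\{q\in\Sigma:\ b_\theta(q)=0\}.$$

The *step* of the horizontal distribution above $q$ is $r(q)=2+\max_\theta\operatorname{ord}_q b_\theta$. The nonconstant *abnormal curves* of $M$ are the horizontal lifts of the curves contained in some $Z_\theta$; see [14, 15].

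### 1.1 Observability and null controllability

**Definition 1.** System (1) is *null controllable in time $T$* if every $f^0$ can be driven to $f(T)=0$ by some $h\in L^2((0,T)\times M)$. By duality, this is equivalent to the *observability* inequality

$$
\|e^{T\Delta_H}f^0\|_{L^2(M)}^2\le C\int_0^T\|e^{t\Delta_H}f^0\|^2_{L^2(\pi^{-1}(\omega))}\,dt\qquad\forall f^0\in L^2(M).\tag{2}
$$

**Definition 2.** A point $q\in\Sigma$ is *regular* in either of the following cases:

- $r(q)\le3$;
- $m=1$ and $B=e\,\phi^k$ near $q$, where $k\ge1$ and $e,\phi$ are analytic with $e(q)\ne0$, $d\phi(q)\ne0$.

Let $K=\Sigma\setminus\omega$, and let $D(q,\delta)$ denote a metric disc. We make two assumptions.

**(H1)** Every point of $K$ is regular, and no $b_\theta$ vanishes on $K\cap\partial\Sigma$.

**(H2)** There is $c_0>0$ such that $\omega\cap D(q,\delta)$ contains a disc of radius $c_0\delta$ for all $q\in\overline\omega$ and $0<\delta<1$.

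On a closed surface, (H1) holds for every $\omega$ when the step is at most three. Assumption (H2) holds when $\omega$ is Lipschitz.

**Theorem 1.** *Assume (H1) and (H2). System (1) is null controllable in some time if and only if*

$$\overline\omega\ \text{ meets every connected component of }Z_\theta,\ \text{ for every }\theta\in\mathbb S^{m-1}.\tag{GC}$$

*If (GC) holds and $\overline\omega\ne\Sigma$, there is $T_{\min}\in(0,\infty)$ such that*

- *(1) is null controllable in every time $T>T_{\min}$;*
- *(1) is not null controllable in any time $T<T_{\min}$.*

Here are four examples. In the first three, $\Delta_H=\partial_x^2+X_2^2$.

| Structure | $\Sigma$ | Connection | Step | (GC): $\overline\omega$ meets |
|---|---|---|---|---|
| Heisenberg | $[-1,1]\times\mathbb T$ | $X_2=\partial_y+x\partial_z$ | 2 | (no condition) |
| Martinet ($k=1$) and higher order | $[-1,1]\times\mathbb T$ | $X_2=\partial_y+x^{k+1}\partial_z$ | $k+2$ on $\{x=0\}$ | the circle $\{x=0\}$ |
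| Engel | $\mathbb T^2$ | $X_2=\partial_y+\cos x\,\partial_{z_1}+\sin x\,\partial_{z_2}$ | 3 everywhere | every circle $\{x=\text{const}\}$ |
| Cartan | $\mathbb S^2$ | $A=\frac12\,q\times dq$, $B(q)=q$ | 3 everywhere | every great circle |

In the second example, one arbitrarily small disc centred on $\{x=0\}$ suffices, however large $k$ is. In the fourth, an open hemisphere suffices and no smaller cap does.

**Corollary 1 (arbitrary step).** *Let $\partial\Sigma=\emptyset$, $m=1$ and $B\not\equiv0$. There is a finite set $F\subset\Sigma$ such that (1) is null controllable in some time whenever $\omega\supset F$.*

**Corollary 2 (boundary control on the Engel and Cartan groups).** *Let $X_1=\partial_x$, and let*

$$X_2=\partial_y+x\partial_{z_1}+\tfrac{x^2}2\partial_{z_2}\ \text{ on }\mathbb R^4\qquad\text{or}\qquad X_2=\partial_y+x\partial_{z_1}+\tfrac{x^2}2\partial_{z_2}+xy\,\partial_{z_3}\ \text{ on }\mathbb R^5.$$

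*For every bounded open set $\mathcal O$ there is $T>0$ with the following property. For each $f^0\in L^2(\mathcal O)$, the equation $\partial_tf=(X_1^2+X_2^2)f$ has a solution $f\in C([0,T];L^2(\mathcal O))$ with $f(0)=f^0$ and $f(T)=0$.*

### 1.2 Singular points

When $m=1$ and $B\not\equiv 0$, only finitely many points are not regular. Assumption (H1) places them in $\omega$. If they are left outside, a large jump of the step is a further obstruction.

**Theorem 2.** *Let $m=1$, and let $U$ be an open set whose closure avoids $\overline\omega\cup\partial\Sigma$. Suppose that every point of $\partial U$ is regular with step at most $s$, and that $U$ contains a point of step $r>2s$. Then (1) is not null controllable in any time.*

For instance, take $\Sigma=\mathbb S^2$ and $B=\operatorname{Re}(q_1+iq_2)^5$. The zero set is connected. The step is $7$ at the poles and at most $3$ elsewhere. A small disc centred at a zero on the equator satisfies (GC), but it does not control (1).

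### 1.3 Motivations and bibliographical comments

#### 1.3.1 Motivations

Beauchard and Cannarsa remarked in [2] that the relation between hypoellipticity and observability was not understood, and they pointed to the way the step varies.

Later work suggested that step two is the limit for null controllability:

- For $\partial_x^2+|x|^{2\gamma}\partial_y^2$ with $\gamma>1$, control away from the singular line fails in every time [3].
- On analytic manifolds of step $r$, Laurent and Léautaud [12] proved that eigenfunctions are observed at cost $e^{C\lambda^{r/2}}$, and that this is optimal in general. For $r\ge3$, the decay $e^{-\lambda T}$ cannot compensate this cost.
- Conjectures recorded by Letrouit, as reported in [5, Section 1], predict an obstruction at all times in step greater than two.

Theorem 1 shows that high step is not itself an obstruction, even when the step is the same at every point. What matters is whether the abnormal curves reach the control region.

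#### 1.3.2 Observability

In step two, finite positive minimal times were found in [3, 2]. Exact values were obtained in [4], and more general control regions for the Grushin equation were studied in [11, 6].

The closest recent work is that of Boulard, Hayat and Trélat [5] on analytic almost-Riemannian surfaces. They compute the minimal time for thin collars in step two. They also prove failure in every time when the control region stays away from a singular circle of step at least three. The necessity of (GC) is an analogue of that obstruction.

The main new statement here is the sufficiency of (GC). We know of no earlier null controllability result for a sub-Laplacian in which points of step at least three lie at positive distance from the control region.

#### 1.3.3 Methods

As in [2], we expand in Fourier series along the fibres and then use the Lebeau–Robbiano iteration [13]. Refinements of that iteration near the critical growth rate appear in [7].

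The Fourier modes solve magnetic heat equations with field $\eta b_\theta$, where $\eta$ is large. Montgomery [14] discovered that their ground states concentrate on $Z_\theta$. Tunnelling along such curves is studied in [1], exponential decay in analytic magnetic wells in [8], and spectral inequalities for constant fields in [17].

The difficulty is that, in step three, the dissipation rate can be as low as $\eta^{2/3}$, while elliptic theory gives the observation cost $e^{C\eta}$. However, modes of energy $\lambda\ll\eta$ live within distance $\delta\sim\lambda/\eta$ of $Z_\theta$. We show that smallness travels along $Z_\theta$ at the cost $e^{C(\sqrt\lambda+\lambda\delta)}$, up to logarithmic factors in the exponent. This is small enough for the iteration to converge uniformly in $\eta$.

Our tool is a complex deformation on which the curvature stays real. It is an elementary relative of Sjöstrand's I-Lagrangian deformations [18].

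### 1.4 Structure of this article

Section 2 contains the Fourier decomposition and the dissipation estimates. Section 3 introduces the deformation. Section 4 proves a spectral inequality. Section 5 proves the theorems and corollaries, and Section 6 lists open problems.

Constants $c,C>0$ never depend on the Fourier mode or on the energy.

## 2. Fourier decomposition and dissipation

### 2.1 Fourier decomposition

The operator $-\Delta_H$ is self-adjoint and nonnegative, so (1) is well posed. For $n\in\mathbb Z^m$, the functions that are locally of the form $u(x)e^{in\cdot z}$ are the sections $u$ of a Hermitian line bundle over $\Sigma$. On them, $-\Delta_H$ acts as the Dirichlet operator $H_n$ with quadratic form

$$Q_n(u)=\int_\Sigma|\nabla u|^2d\sigma,\qquad\nabla=d-i\,n\cdot A.$$

We write $\eta=|n|$ and, if $n\neq0$, $\theta=n/\eta$. On a simply connected set, any real form $a$ with $da=b_\theta\,d\sigma$ gives a unitary gauge in which $\nabla=d-i\eta a$. The norms of $L^2(\Sigma)$ and $L^2(\omega)$ are denoted by $\|\cdot\|$ and $\|\cdot\|_\omega$.

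By Parseval's identity, (1) is null controllable in time $T$ if and only if all the equations $u'+H_nu=\mathbf 1_\omega h$ are, with a cost independent of $n$.

For $\lambda\ge1$, let $E_n(\lambda)$ be the span of the eigenfunctions of $H_n$ with eigenvalue at most $\lambda$. The diamagnetic inequality $\operatorname{Tr}e^{-tH_n}\le\operatorname{Tr}e^{-tH_0}$ (see [9]), with $t=1/\lambda$, gives

$$\dim E_n(\lambda)\le C\lambda.\tag{3}$$

We also use the classical spectral inequality [13, 10]. On a compact connected Riemannian manifold with Dirichlet conditions, a combination $f$ of Laplace eigenfunctions with eigenvalues at most $\Lambda$ satisfies $\|f\|_{L^2}\le Ce^{C\sqrt\Lambda}\|f\|_{L^2(O)}$, for any fixed nonempty open set $O$.

Now $\Delta_H+\Delta_z$ is a Riemannian Laplacian on $M$, and it acts on the $n$-th mode as $-(H_n+\eta^2)$. Hence

$$\|u\|\le e^{C(\eta+\sqrt\lambda)}\|u\|_\omega\qquad\forall u\in E_n(\lambda).\tag{4}$$

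### 2.2 Normal charts

Let $q$ be a regular interior point, let $\theta_0\in\mathbb S^{m-1}$, and put $k=\operatorname{ord}_qb_{\theta_0}$. For $\theta$ near $\theta_0$ there are analytic coordinates $(x,y)$ near $q$, depending analytically on $\theta$ and centred at $q$ when $\theta=\theta_0$, in which

$$b_\theta\,d\sigma=x^k\,dx\wedge dy.$$

To construct them, take for $x$ any coordinate if $k=0$, take $x=b_\theta$ if $k=1$, and take $x=\phi$ from Definition 2 if $k\ge2$. In the last case $m=1$, so $\theta=\theta_0$. For any complementary coordinate $y'$ we have $b_\theta\,d\sigma=\beta(x,y')\,x^kdx\wedge dy'$ with $\beta\neq0$. Then set $y=\int_0^{y'}\beta(x,t)\,dt$.

We call this a *normal chart of order $k$*. In it we use the gauge

$$a=p(x)\,dy,\qquad p(x)=\frac{x^{k+1}}{k+1}.$$

With summation over repeated indices, the equation $H_nu=\zeta u$ reads

$$-\nabla_j(\gamma^{jl}\nabla_lu)=\zeta wu,\qquad\nabla_1=\partial_x,\quad\nabla_2=\partial_y-i\eta p(x).\tag{5}$$

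Here $w\,dx\,dy$ is the area element and $\gamma/w$ is the inverse metric.

Write $R_s=(-s,s)^2$. We fix $\ell>0$ so that, for all $\theta$ near $\theta_0$, the chart contains $\overline{R_{7\ell}}$ and $\gamma,w$ are holomorphic and uniformly bounded on a fixed complex neighbourhood of $\overline{R_{7\ell}}$.

### 2.3 Dissipation speed

The following bounds are classical; see [14]. The norms are Euclidean.

**Lemma 1.** *Let $v\in H^1(\mathbb R^2)$ have compact support, and let $a$ be a smooth real $1$-form.*

*(i) If $da=\beta\,dx\wedge dy$ and $\beta\ne0$ on $\operatorname{supp}v$, then $\|dv-i\eta av\|^2\ge\eta\int|\beta||v|^2$.*

*(ii) If $a=p(x)\,dy$ with $k\ge 0$, then $\|dv-i\eta av\|^2\ge c\,\eta^{2/(k+2)}\|v\|^2$.*

**Proof.** (i) Integration by parts gives $0\le\|\nabla_1v\pm i\nabla_2v\|^2=\|\nabla v\|^2\mp\eta\int\beta|v|^2$. Apply this separately to the parts of $v$ supported in $\{\beta>0\}$ and in $\{\beta<0\}$.

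(ii) After a Fourier transform in $y$ and a dilation in $x$, it suffices to show that
$$\int|\varphi'|^2+(p-\xi)^2|\varphi|^2\ge c\int|\varphi|^2$$
uniformly in $\xi\in\mathbb R$. The polynomial $p-\xi$ has fixed degree and fixed leading coefficient. So $|p-\xi|\ge c$ on at least half of each unit interval. Poincaré's inequality on these intervals gives the claim. $\square$

## 3. Magnetic equations in the complex domain

### 3.1 Holomorphic extension

**Lemma 2.** *Let $\gamma^{jl},w,\alpha_j$ be holomorphic and bounded by $\Lambda$ on the unit polydisc of $\mathbb C^2$. Assume that, at real points, the $\alpha_j$ are real, $\operatorname{Re}w\ge1/\Lambda$, and $\operatorname{Re}(\gamma^{jl}\xi_l\bar\xi_j)\ge|\xi|^2/\Lambda$ for all $\xi\in\mathbb C^2$.*

*There are $r_0,C>0$, depending only on $\Lambda$, with the following property. For $\eta\ge0$ and $\zeta\in\mathbb C$, every solution of*
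$$-(\partial_j-i\eta\alpha_j)\gamma^{jl}(\partial_l-i\eta\alpha_l)u=\zeta wu\quad\text{in }R_1$$
*extends holomorphically to the polydisc of radius $r_0$, where*
$$|u|\le Ce^{C(\eta+|\zeta|^{1/2})}\|u\|_{L^2(R_1)}.$$

**Proof.** Choose $\tau\in\mathbb C$ with $\tau^2=\zeta+\eta^2$. The function $U=u(x,y)e^{i\eta t+\tau s}$ solves
$$(\partial_j-\alpha_j\partial_t)\gamma^{jl}(\partial_l-\alpha_l\partial_t)U+w(\partial_t^2+\partial_s^2)U=0\quad\text{in }(-1,1)^4.$$
This equation is elliptic, has analytic coefficients, and involves neither $\eta$ nor $\zeta$. By the interior analytic estimates [16], $U$ extends to a polydisc and is bounded there by $C\|U\|_{L^2}$. The radius and the constant depend only on $\Lambda$. Take $s=t=0$. $\square$

In particular, solutions of (5) are holomorphic on a complex neighbourhood of $\overline{R_{6\ell}}$ that does not depend on $\eta$ or $\zeta$. They satisfy (5) there.

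### 3.2 A deformation that keeps the field real

Let $G(x,y)$ be a smooth real function with bounded derivatives. If $k\ge1$, assume that $G=pg$ with $g$ smooth and compactly supported. Then $G_p:=x^{-k}\partial_xG$ is smooth. For small real $\rho$, define $\Phi_\rho=(X,Y)$ by

$$
X=\begin{cases}x-i\rho\,G_y,&k=0,\\ x\,(1-i\rho\,g_y)^{1/(k+1)},&k\ge1,\end{cases}\qquad\quad Y=y+i\rho\,G_p .
$$

In both cases $p(X)=p(x)-i\rho G_y$. Put

$$W=pG_p-G,\qquad a_\rho=p\,dy+\rho^2G_y\,dG_p,\qquad\nabla^\rho=d-i\eta a_\rho.$$

The form $a_\rho$ is real.

**Lemma 3.** *Let $u$ be a holomorphic solution of (5) near the range of $\Phi_\rho$. Then $v_\rho=e^{\eta\rho W}u\circ\Phi_\rho$ satisfies*

$$-\nabla^\rho_j(\gamma_\rho^{jl}\nabla^\rho_lv_\rho)=\zeta w_\rho v_\rho,\qquad\nabla^\rho v_\rho=e^{\eta\rho W}J^{T}\,(\nabla u)\circ\Phi_\rho,\tag{6}$$

*where $J=D\Phi_\rho$. The coefficients do not depend on $\eta$ or $\zeta$, and*

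$$\gamma_\rho=\gamma+O(\rho),\qquad w_\rho=w+O(\rho),\qquad da_\rho=(1+O(\rho^2))\,x^kdx\wedge dy.$$

**Proof.** Since $dG=G_p\,dp+G_y\,dy$, we have $dW=p\,dG_p-G_y\,dy$. Therefore
$$\Phi_\rho^*a=(p-i\rho G_y)(dy+i\rho\,dG_p)=a_\rho+i\rho\,dW,$$
and so $d-i\eta\Phi_\rho^*a=e^{-\eta\rho W}\nabla^\rho e^{\eta\rho W}$.

The pullback of holomorphic forms by $\Phi_\rho$ commutes with $d$. The usual change of variables for an operator in divergence form thus gives (6), with
$$\gamma_\rho=(\det J)\,J^{-1}(\gamma\circ\Phi_\rho)J^{-T},\qquad w_\rho=(\det J)\,w\circ\Phi_\rho.$$

Finally, $da_\rho=dp\wedge dy+\rho^2dG_y\wedge dG_p$. If $k\ge1$, the form $dG_y=d(pg_y)$ is $x^k$ times a smooth form. $\square$

So the deformation changes the metric, which stays elliptic, and leaves the field real with the same zero set. In particular, Lemma 1(i) still applies.

### 3.3 Growth along an abnormal curve

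**Proposition 1.** *Fix a normal chart of order $k\ge1$ and a number $L\ge1$. There are $\rho_0,\delta_0,C>0$ with the following property. Suppose that $n\ne0$ and*
$$\lambda\ge\eta^{2/(k+2)},\qquad\delta:=(\lambda/\eta)^{1/k}\le\delta_0.$$
*Then every $u\in E_n(\lambda)$ with $\|u\|=1$ satisfies*
$$|u|\le e^{C\Psi},\qquad\Psi:=\sqrt\lambda+\lambda\delta,$$
*on the complex domain*
$$\mathcal D=\{|x|<2L\delta\}\times\{|\operatorname{Re}y|<3\ell,\ |\operatorname{Im}y|<\rho_0\}.$$

**Proof.** The assumptions give
$$\eta\delta^k=\lambda,\qquad\delta^{-1}\le\sqrt\lambda.\tag{7}$$
By (3) and the Cauchy–Schwarz inequality, it suffices to treat a normalized eigenfunction, with eigenvalue $\mu\in[0,\lambda]$.

Take $g\in C_c^\infty(R_{5\ell})$ equal to $1$ on $R_{4\ell}$, and put $G=pg$. Then
$$G_p=g+\frac{xg_x}{k+1},\qquad W=\frac{p\,xg_x}{k+1}.$$
Hence $v_\rho(x,y)=u(x,y+i\rho)$ on $R_{4\ell}$, and $v_\rho=u$ outside $R_{5\ell}$. By Lemma 2, $v_\rho$ is defined for $|\rho|\le\rho_0$, where $\rho_0$ is small and independent of $\eta$ and $\mu$. Set
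$$I(\rho)=\int_{R_{6\ell}}|v_\rho|^2\,dx\,dy.$$

*Step 1: energy estimates.* Let $\varphi$ be real, Lipschitz and compactly supported in $R_{6\ell}$. Multiply the equation in (6) by $\varphi^2\bar v_\rho$, integrate and take real parts. For $\rho_0$ small, this gives
$$\|\varphi\nabla^\rho v_\rho\|^2+\|\nabla^\rho(\varphi v_\rho)\|^2\le C\lambda\|\varphi v_\rho\|^2+C\big\||d\varphi|\,v_\rho\big\|^2.\tag{8}$$
Let $\chi\in C_c^\infty(R_{6\ell})$ equal $1$ on $R_{5\ell}$. The choice $\varphi=\chi$ yields
$$\int_{R_{5\ell}}|\nabla^\rho v_\rho|^2\le C\lambda\,I(\rho).\tag{9}$$

Next take $\varphi=\chi\,\big(|x|^{1/2}-(L_1\delta)^{1/2}\big)_+$ with $L_1\ge1$. Then $|d\varphi|^2\le C/\delta$, so Lemma 1(i) and (8) give
$$\eta\int|x|^k\varphi^2|v_\rho|^2\le C\lambda\int\varphi^2|v_\rho|^2+C\delta^{-1}I(\rho),$$
with $C$ independent of $L_1$. On the support of $\varphi$ we have $\eta|x|^k\ge L_1^k\lambda$. We fix $L_1$ so large that the first term on the right is absorbed.

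On $R_{5\ell}\cap\{|x|\ge4L_1\delta\}$ we have $\varphi^2\ge|x|/4$. On the rest of $R_{5\ell}$ we have $\eta|x|^{k+1}\le C\lambda\delta$. With (7), it follows that
$$\eta\int_{R_{5\ell}}|x|^{k+1}|v_\rho|^2\le C(\lambda\delta+\delta^{-1})I(\rho)\le C\Psi\,I(\rho).\tag{10}$$

*Step 2: differentiation in $\rho$.* We have
$$\partial_\rho v_\rho=\eta Wv_\rho+e^{\eta\rho W}\Big[(\nabla_1u)\circ\Phi_\rho\;\partial_\rho X+(\nabla_2u+i\eta pu)\circ\Phi_\rho\;\partial_\rho Y\Big].$$
Both $W$ and $p(X)$ are $O(|x|^{k+1})$. By the second identity in (6),
$$|\partial_\rho v_\rho|\le C\big(|\nabla^\rho v_\rho|+\eta|x|^{k+1}|v_\rho|\big).$$
Moreover, $\partial_\rho v_\rho=0$ outside $R_{5\ell}$. So (9) and (10) imply $|I'|\le C\Psi I$. Since $I(0)\le C$, Gronwall's lemma gives
$$\|u(\cdot,\cdot+i\rho)\|_{L^2(R_{4\ell})}\le e^{C\Psi}\qquad\text{for }|\rho|\le\rho_0.\tag{11}$$

*Step 3: the transverse variable.* Fix $|y_0|<3\ell$ and $|\rho|<\rho_0$. For small $\delta'>0$, consider
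$$(x',y')\longmapsto u(\delta'x',\,y_0+i\rho+\delta'y').$$
This function solves an equation as in Lemma 2, with $\alpha=(0,p(x'))$ and with parameters $\eta\delta'^{\,k+2}$ and $\mu\delta'^2$. The constant $\Lambda$, and hence $r_0$, does not depend on $\delta'$.

Take $\delta'=2L\delta/r_0$, which is small if $\delta_0$ is. Since $\eta\delta^{k+2}=\lambda\delta^2$, Lemma 2 and (11) give
$$|u(x,y_0+i\rho)|\le C\delta^{-1}e^{C(\lambda\delta^2+\delta\sqrt\lambda)}e^{C\Psi}\qquad\text{for complex }|x|<2L\delta.$$
By (7), the right-hand side is at most $e^{C\Psi}$ for a larger $C$. $\square$

## 4. Spectral inequality for a tube

### 4.1 Propagation of smallness in a thin strip

In the setting of Proposition 1, consider the real strip
$$S=\{|x|\le L\delta,\ |y|\le2\ell\}.$$

**Lemma 4.** *Fix $c_1>0$ and let $\delta$ be small. Let $F$ be holomorphic on $\mathcal D$ with $|F|\le1$, and let $E=E_1\times E_2\subset S$ be a square of side $c_1\delta$. Then*
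$$\sup_S|F|\le C\big(\delta^{-1}\|F\|_{L^2(E)}\big)^{\kappa},\qquad\kappa=\frac{c}{\log(1/\delta)}.$$

**Proof.** Cauchy's estimates give $|dF|\le C/\delta$ on $S$. If $\epsilon=\sup_E|F|$, then $|F|\ge\epsilon/2$ on a subset of $E$ of area at least $c\epsilon^2\delta^2$. Hence $\epsilon\le C(\delta^{-1}\|F\|_{L^2(E)})^{1/2}$.

Consider the rectangle $\{|\operatorname{Re}y|<3\ell,\ |\operatorname{Im}y|<\rho_0\}$. The Green potential of the uniform probability measure on $E_2$ is at most $C\log(1/\delta)$ everywhere, and at least $c$ on $[-2\ell,2\ell]$. So the harmonic measure of $E_2$, seen from $[-2\ell,2\ell]$, is at least $c/\log(1/\delta)$. The two-constants theorem gives
$$|F|\le\epsilon^{c/\log(1/\delta)}\quad\text{on }E_1\times[-2\ell,2\ell].$$

In the disc $\{|x|<2L\delta\}$, the harmonic measure of $E_1$ seen from $[-L\delta,L\delta]$ is at least $c$, by scaling. A second application of the two-constants theorem concludes the proof. $\square$

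### 4.2 Observability of frequency packets

**Proposition 2.** *Assume (H1), (H2) and (GC). There are $C,\nu>0$ such that, for all $n\ne0$, $\lambda\ge1$ and $u\in E_n(\lambda)$,*
$$\|u\|\le e^{\psi_n(\lambda)}\|u\|_\omega,\qquad\psi_n(\lambda)=C\Big(\lambda^{2/3}+\lambda\min\big\{(\lambda/\eta)^\nu,\ \eta/\lambda\big\}\Big).\tag{12}$$
*For $n=0$, the same holds with $\psi_0(\lambda)=C\lambda^{2/3}$.*

**Proof.** For any fixed $\varepsilon>0$, inequality (4) covers the range $\lambda\ge\varepsilon\eta$, including $n=0$. We therefore assume $\lambda\le\varepsilon\eta$, with $\varepsilon$ to be chosen, and $\|u\|=1$. By compactness of $\mathbb S^{m-1}$, it suffices to treat $\theta$ in a neighbourhood of a given $\theta_0$.

*Step 1: a covering.* Cover $K$ by finitely many open sets $V_1,\dots,V_N$ of two kinds:

- squares $R_\ell$ of normal charts centred at points of $Z_{\theta_0}\cap K$, which exist by (H1) and have order $k\ge1$;
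- coordinate patches on which $|b_{\theta_0}|\ge c$.

Choose smooth functions with $\sum_{i=0}^N\chi_i^2=1$, $\operatorname{supp}\chi_0\subset\omega$ and $\operatorname{supp}\chi_i\subset V_i$ for $i\geq1$.

For $\theta$ near $\theta_0$, each $\chi_i$ of the first kind is still supported in the square $R_\ell$ of the corresponding $\theta$-chart. On the patches of the second kind, $|b_\theta|\ge c/2$. Hence $Z_\theta\cap K$ is covered by the arcs
$$\Gamma_i=\{x=0,\ |y|<\ell\}$$
of the charts of the first kind. Each arc is open in $Z_\theta$.

*Step 2: concentration near $Z_\theta$.* We have $Q_n(\chi_iu)\le C\lambda$. For a patch of the second kind, Lemma 1(i) gives $\|\chi_iu\|^2\le C\lambda/\eta\le C\varepsilon$.

Let $\varepsilon_1\in(0,1)$. Call a normal chart of order $k$ *active* if $\lambda\ge\varepsilon_1\eta^{2/(k+2)}$. For an inactive chart, Lemma 1(ii) gives $\|\chi_iu\|^2\le C\varepsilon_1$.

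For an active chart, put $\lambda'=\lambda/\varepsilon_1$ and $\delta=(\lambda'/\eta)^{1/k}$, so that (7) holds with $\lambda'$ in place of $\lambda$. Let $\vartheta(x)$ vanish for $|x|\le L\delta/2$, equal $1$ for $|x|\ge L\delta$, and satisfy $|\vartheta'|\le C/\delta$. By Lemma 1(i),
$$\eta(L\delta/2)^k\|\vartheta\chi_iu\|^2\le C(\lambda+\delta^{-2})\le C\lambda'.$$
Thus $\|\vartheta\chi_iu\|^2\le C(2/L)^k$, with $C$ independent of $\varepsilon_1$ and $L$.

Choose $\varepsilon_1$ small, then $L$ large, then $\varepsilon$ small. Note that $\delta\le(\varepsilon/\varepsilon_1)^{1/k}$ is then small. Writing $S_i$ for the strip $S$ of the $i$-th chart, we can arrange that:

- Proposition 1 and Lemma 4 apply at energy $\lambda'$ in all active charts;
- $D(q,\delta)\subset S_i$ for every $q\in\Gamma_i$;
- the errors above add up to at most $1/2$.

Therefore
$$\frac12\le\|u\|_\omega^2+C\sum_{i\ \mathrm{active}}\sup_{S_i}|u|^2.\tag{13}$$

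*Step 3: chains of arcs.* Every $\Gamma_i$ is linked to an arc meeting $\overline\omega$ by a chain of at most $N$ successively intersecting arcs.

Indeed, let $\mathcal C$ be the union of all arcs linked to $\Gamma_i$, and suppose that $\mathcal C\cap\overline\omega=\emptyset$. The set $\mathcal C$ is open in $Z_\theta$. A limit point of $\mathcal C$ lies in $Z_\theta\cap K$, hence in some arc, and that arc meets $\mathcal C$. So $\mathcal C$ is also closed. It then contains a component of $Z_\theta$, which contradicts (GC).

On an arc, $b_\theta$ vanishes to order exactly $k$. All charts in a chain therefore have the same $k$. If one of them is active, they all are, with the same $\delta$.

*Step 4: propagation.* Fix an active chart $i$ and its chain. By Proposition 1, $|u|\le\mathcal M$ on the domains $\mathcal D$ of the chain, where
$$\mathcal M=e^{C(\sqrt{\lambda'}+\lambda'\delta)}\ge\delta^{-1}.$$

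Let $q\in\Gamma_j\cap\overline\omega$ lie on the last arc. By (H2), $\omega\cap S_j$ contains a square of side $c_1\delta$. Lemma 4, applied to $u/\mathcal M$, gives
$$\sup_{S_j}|u|/\mathcal M\le C\|u\|_\omega^{\kappa}.$$

If two arcs meet at $q'$, both strips contain $D(q',\delta)$. Also, $|u|$ does not depend on the gauge at real points. So Lemma 4 carries smallness from one strip to the next. After at most $N$ applications,
$$\sup_{S_i}|u|\le C\mathcal M\,\|u\|_\omega^{\kappa^N}.$$

*Step 5: conclusion.* By (13), either $\|u\|_\omega\ge1/2$ or, for some active chart,
$$\log\frac1{\|u\|_\omega}\le C(\sqrt\lambda+\lambda\delta)\Big(\log\frac1\delta\Big)^N.$$
We have $\delta^{-1}\le C\sqrt\lambda$ and $\delta(\log\frac1\delta)^N\le C\delta^{1/2}$. This proves (12), with $\nu=1/(2k_{\max})$ and $k_{\max}$ the largest order of a chart. $\square$

## 5. Observability from a tube

### 5.1 Observability in large time

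**Proposition 3.** *Under (H1), (H2) and (GC), system (1) is null controllable in some time.*

**Proof.** Fix $n$ and write $\psi^j=\psi_n(2^j)$ for $j\ge0$. By (12), there is $\Theta$ independent of $n$ such that
$$\sum_{j\ge0}2^{-j}\psi^j\le\Theta.\tag{14}$$
Indeed, the terms $\min\{(2^j/\eta)^\nu,\ \eta2^{-j}\}$ decay geometrically on both sides of $2^j=\eta$.

Put $\tau_j=2^{-j}(\psi^{j+1}+2)$. For $u\in E_n(2^j)$, contractivity of the semigroup and (12) give
$$\|e^{-\tau_jH_n}u\|^2\le\tau_j^{-1}e^{2\psi^j}\int_0^{\tau_j}\|e^{-tH_n}u\|_\omega^2\,dt.$$
By duality, any state $u_j$ can be driven in time $\tau_j$ to a state orthogonal to $E_n(2^j)$, using a control with
$$\|h_j\|_{L^2}\le\tau_j^{-1/2}e^{\psi^j}\|u_j\|.$$
The new state has norm at most $2e^{\psi^j}\|u_j\|$. Let it evolve freely for a further time $\tau_j$, and call the result $u_{j+1}$. Then
$$e^{\psi^{j+1}}\|u_{j+1}\|\le2e^{\psi^{j+1}-2^j\tau_j}e^{\psi^j}\|u_j\|\le\tfrac13e^{\psi^j}\|u_j\|.$$

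Starting from $u_0$, we obtain $u_j\to0$ and
$$\sum_j\|h_j\|_{L^2}^2\le\sum_j2^j9^{-j}e^{2\psi^0}\|u_0\|^2\le2e^{2\Theta}\|u_0\|^2.$$
The total time is $2\sum_j\tau_j\le4\Theta+8$. Both bounds are independent of $n$, so Section 2.1 concludes the proof. $\square$

### 5.2 Obstructions to observability

The next estimate shows that a closed curve on which the field does not vanish is a barrier for all times.

**Proposition 4.** *Fix $\theta$. Let $U$ be an open set whose closure avoids $\overline\omega\cup\partial\Sigma$. Assume that $\overline U$ is a surface whose boundary consists of analytic closed curves on which $b_\theta\ne0$. Let $U_0\subset U$ be compact. Then there are $C,\rho>0$ such that*
$$\|e^{-tH_n}u^0\|_\omega\le Ce^{-\rho\eta}\|u^0\|$$
*for all $t>0$, all $n\in\mathbb Z^m\setminus\{0\}$ with $n/|n|=\theta$, and all $u^0$ supported in $U_0$.*

**Proof.** *Step 1: a deformation along $\partial U$.* Near each boundary curve, take analytic tubular coordinates $(s,y)$ with $y\in\mathbb R/\mathbb Z$ and $U=\{s<0\}$. Orient $y$ so that $b_\theta\,d\sigma=\beta\,ds\wedge dy$ with $\beta>0$, and put $x=\int_0^s\beta(t,y)\,dt$. Then $b_\theta\,d\sigma=dx\wedge dy$. Choose $\ell$ so that the annuli $\{|x|<2\ell\}$ are disjoint from each other and from $U_0\cup\overline\omega$.

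On the universal cover of an annulus we have $\nabla=d-i\eta x\,dy$. Sections are functions such that $u(x,y+1)$ is a fixed unimodular multiple of $u(x,y)$.

We use Section 3.2 with $k=0$ and $G=G(x)$, where $G=0$ for $x\le-\ell$ and $G=-1$ for $x\ge\ell$. Then
$$\Phi_\rho(x,y)=(x,\,y+i\rho G'(x)),\qquad a_\rho=x\,dy,\qquad W=xG'-G.$$
Outside the annuli, let $\Phi_\rho$ be the identity, and let $W=0$ in $U$ and $W=1$ off $U$.

*Step 2: the resolvent.* Let $\zeta\ne0$ with $|\arg\zeta|\ge\pi/4$, and put $u=(H_n-\zeta)^{-1}u^0$. On the annuli, $u$ solves (5). By Lemma 2, $v=e^{\eta\rho W}u\circ\Phi_\rho$ is defined for a small $\rho>0$ independent of $n$ and $\zeta$. It is a section of the same bundle as $u$.

The deformation is trivial on $U_0$. Testing (6) against $v$ therefore gives
$$\mathfrak q(v)-\zeta\,\mathfrak m(v)=\langle u^0,v\rangle.$$
Here $\mathfrak q(v)$ and $\mathfrak m(v)$ are $Q_n(v)$ and $\|v\|^2$ with $\gamma,w$ replaced by $\gamma_\rho,w_\rho$ on the annuli.

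For $\rho$ small, both numbers lie in the sector $|\arg|\le\pi/16$, and $|\mathfrak m(v)|\ge c\|v\|^2$. It follows that $|\zeta|\,\|v\|\le C\|u^0\|$. Since $v=e^{\eta\rho}u$ on $\omega$,
$$\|(H_n-\zeta)^{-1}u^0\|_\omega\le Ce^{-\rho\eta}|\zeta|^{-1}\|u^0\|.$$

*Step 3: the semigroup.* Write $e^{-tH_n}$ as a Cauchy integral of the resolvent over the boundary of $\{|\arg\zeta|<\pi/4\}\cup\{|\zeta|<1/t\}$. On this contour, $\int|e^{-t\zeta}|\,|d\zeta|/|\zeta|$ is bounded independently of $t$. $\square$

We shall test (2) on the following data. Suppose that $b_\theta$ vanishes to order at least $k\ge0$ at an interior point $q$. In coordinates $\mathbf x$ centred at $q$, there is a gauge with $|a|\le C|\mathbf x|^{k+1}$.

For large $\eta$, let $u^0$ be the normalized multiple of $\varphi(\eta^{1/(k+2)}\mathbf x)$, where $\varphi$ is a fixed bump function. Then $Q_n(u^0)\le C\eta^{2/(k+2)}$. Jensen's inequality for the spectral measure of $u^0$ gives
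$$\|e^{-TH_n}u^0\|\ge e^{-TQ_n(u^0)}\ge\exp\big(-CT\eta^{2/(k+2)}\big).\tag{15}$$

### 5.3 Proof of Theorem 1

Sufficiency is Proposition 3.

*Necessity.* Suppose that a component $\mathcal C$ of some $Z_\theta$ avoids $\overline\omega$. By (H1), it also avoids $\partial\Sigma$, and it is a closed analytic curve isolated in $Z_\theta$. A thin tubular neighbourhood $U$ of $\mathcal C$ satisfies the hypotheses of Proposition 4.

We may assume that $\theta$ is a rational direction. This is automatic if $m=1$. If $m\ge2$, then $b_\theta$ changes sign across $\mathcal C$. So, for a nearby rational direction, the field is still nonzero on $\partial U$ and still has a zero in $U$.

Centre $u^0$ at such a zero, and let $n\to\infty$ in the direction $\theta$. Inequality (2), Proposition 4 and (15) with $k=1$ would give
$$e^{-CT\eta^{2/3}}\le C_Te^{-\rho\eta}.$$
This is false for large $\eta$, whatever $T$ is.

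*Positivity of $T_{\min}$.* Suppose that $\overline\omega\ne\Sigma$, and take $\theta=(1,0,\dots,0)$. By (H1), $b_\theta$ does not vanish identically on the open set $\Sigma\setminus\overline\omega$. Let $U$ be a small disc in this set, with $b_\theta\ne0$ on $\overline U$. Now (2), Proposition 4 and (15) with $k=0$ give
$$e^{-CT\eta}\le C_Te^{-\rho\eta}\quad\text{for all large }\eta.$$
Hence $T\ge\rho/C$.

Null controllability in one time implies it in all larger times. So we may take for $T_{\min}$ the infimum of the admissible times. $\square$

### 5.4 Proof of Theorem 2

Take $n=\eta\ge1$. Cover $\partial U$ by finitely many normal charts, which have order $k\le s-2$. By Lemma 1(ii), there is a neighbourhood $V$ of $\partial U$ such that
$$\eta^{2/s}\|v\|^2_{L^2(V)}\le C\big(Q_n(v)+\|v\|^2\big)$$
for all $v$ in the form domain.

For small $\epsilon$, the function $\varphi=\min\{1,\operatorname{dist}(\cdot,U)/\epsilon\}$ equals $0$ on $U$ and $1$ on $\omega$, and $d\varphi$ is supported in $V$. Let $\tau=c\eta^{1/s}$ with $c$ small. For $u^0$ supported in $U$, the function $v=e^{\tau\varphi}e^{-tH_n}u^0$ satisfies
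$$\frac12\frac d{dt}\|v\|^2=-Q_n(v)+\tau^2\big\||d\varphi|\,v\big\|^2\le C\|v\|^2.$$
Hence $\|e^{-tH_n}u^0\|_\omega\le e^{Ct-c\eta^{1/s}}\|u^0\|$.

Centre the data of (15) at the point of step $r$, with $k=r-2$. Since $2/r<1/s$, inequality (2) fails for every $T$. $\square$

### 5.5 Proof of the corollaries

*Corollary 1.* A reduced germ of plane analytic curve is smooth except possibly at its base point. Applied to the reduced equation of $\{B=0\}$, this shows that the non-regular points are isolated. So there are finitely many of them. The compact analytic set $\{B=0\}$ also has finitely many components.

Let $F$ be a nonempty finite set that contains the non-regular points and one point of each component. Any open set containing $F$ contains a union of small disjoint discs centred on $F$. This union satisfies (H1), (H2) and (GC). $\square$

*Corollary 2.* Let $\Sigma$ be a large closed disc in the $(x,y)$-plane, and let $\omega$ be a thin collar of its boundary. Make the variables $z_j$ periodic with a large period, so that $\mathcal O$ embeds in $\pi^{-1}(\Sigma\setminus\overline\omega)$.

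After rescaling $z$, the field $B$ is a nonzero multiple of $(1,x)$ or $(1,x,y)$. The step is therefore three everywhere. Each $Z_\theta$ is empty or is the intersection of $\Sigma$ with a line, so (GC) holds. Extend $f^0$ by zero, apply Theorem 1, and restrict the controlled solution to $\mathcal O$. $\square$

## 6. Conclusion and open problems

For the structures considered here, abnormal curves determine which tubes control the heat equation. Three questions remain open.

1. **Singular points outside $\overline\omega$.** Theorem 2 gives an obstruction when the step jumps by a factor greater than two. We do not know whether (GC) suffices for smaller jumps, even at a normal crossing $B=xy$.
2. **The value of $T_{\min}$.** Our proof shows that it is positive and finite, but does not compute it.
3. **Non-abelian structure groups.** For a ball rolling on a surface, the abnormal curves project to geodesics. It is natural to ask whether the geometric control condition of the wave equation then implies null controllability of the heat equation in large time.
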